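\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\svect}{\underline{\rm vect}\;}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Fl}{Fl}
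\DeclareMathOperator{\IGr}{IGr}

\begin{document}
\title[Universality of recollements of vector bundles]
{Universality of recollements of vector bundles, and phantoms on flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the categories that occur in recollements of the stable categories of vector bundles on
weighted projective lines with algebraic parameters. In characteristic zero they are exactly the admissible
subcategories of categories which have a full exceptional collection and are defined over $\Qb$.
The same answer holds for the derived categories of flag varieties, of symplectic Grassmannians and of
a sequence of toric Fano varieties. In particular, each of these families contains phantoms, and large flag varieties carry
exceptional collections of maximal length which are not full.
\end{abstract}

\maketitle

\section{Introduction}

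Let $k$ be a field of characteristic zero, and let $\X=\X(\mathbf{p},\boldsymbol\lambda)$ be a weighted projective
line \cite{GL} with weights $p_1,\dots,p_n$. Its vector bundles, taken modulo line bundles, form a triangulated category
$\svect\X$, which is the graded singularity category of the homogeneous coordinate algebra \cite{KLM}.
Chen \cite{Ch} showed that lowering one weight produces a recollement of $\svect\X$. For $n=3$ he identified the third
term as another stable category of vector bundles. For $n>3$ he left its nature open.
Behind this lies a general question: which categories can be an outer term of a recollement of $\svect\X$? In other words,
what are its admissible subcategories?

The category $\svect\X$ has a full exceptional collection \cite{HIMO}, and the same question has been much studied for varieties
with such a collection. The main test case is that of \emph{phantoms}, the nonzero admissible subcategories whose Grothendieck group
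and Hochschild homology vanish. They were first found on varieties of general type \cite{BGKS,GO}. Efimov \cite{Ef}
showed that they occur in abstract categories with a full exceptional collection. Krah \cite{Kr} found one
on the blow-up of $\mathbb{P}^2$ in ten general points, and thereby disproved the conjecture in \cite{Ku}
that an exceptional collection as long as a full one is itself full. On the other hand, $\mathbb{P}^2$ has no phantoms \cite{Pi}.
For homogeneous varieties, fullness of collections of the right length is a central problem; see \cite{KP}.
To our knowledge, no phantom was known on a rational homogeneous variety, on a toric variety, or in any $\svect\X$.

In this paper we answer the question above, with $\X$ allowed to vary, and we obtain the same answer for three families of
rigid Fano varieties. We write $\Fl_n$ for the variety of complete flags in $k^n$, $\IGr(r,2m)$ for the
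Grassmannian of isotropic $r$-planes in a symplectic space of dimension $2m$, and $\mathbb{F}_1$ for the blow-up of $\mathbb{P}^2$ in a point.

\vskip 5pt

\noindent {\bf Theorem A.} \emph{Let $k$ be algebraically closed. For a smooth and proper dg category $\cA$ over $k$, the following are equivalent:
\begin{enumerate}
\item $\cA$ is the scalar extension of an admissible subcategory of a proper dg category over $\Qb$ with a full exceptional collection;
\item $\cA$ is an admissible subcategory of $\svect\X$ for some weighted projective line $\X$ with parameters in $\mathbb{P}^1(\Qb)$;
\item $\cA$ is an admissible subcategory of $\D^b(\Fl_n)$ for some $n$;
\item $\cA$ is an admissible subcategory of $\D^b(\mathbb{F}_1^N)$ for some $N$;
\item $\cA$ is an admissible subcategory of $\D^b(\IGr(r,2m))$ for some $r$ and $m$.
\end{enumerate}}

\vskip 5pt

\noindent {\bf Theorem B.} \emph{There are phantoms in $\svect\X$ whenever $\X$ has sufficiently many weights $\geq 3$, in $\D^b(\Fl_n)$
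and $\D^b(\mathbb{F}_1^N)$ for all large $n$ and $N$, and in $\D^b(\IGr(r,2m))$ for suitable $r$ and $m$. In the first three cases there
is an exceptional collection which is not full, although its length is the rank of the Grothendieck group.}

\vskip 5pt

These results are contained in Theorems \ref{thm:main} and \ref{thm:phantom}. There we also show that the unidentified
term in Chen's recollement is universal in the same sense.

The closest earlier result is due to Orlov \cite{Or16}: every category with a full exceptional collection embeds in the derived category of a tower of projective
bundles. That tower is built from the category and inherits its moduli. Here the ambient categories are prescribed in advance, and the moduli
have to be absorbed by the embedding. We follow Orlov in adding one exceptional object at a time. The new step is to write the gluing
datum as the chain complex of a filtered simplicial complex, and to adjoin the faces of this complex to a poset. The presentation of diagrams of vector spaces by
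filtered complexes comes from persistence theory \cite{CZ}. Subcategories of Dynkin type $A$ on homogeneous varieties appear
in \cite{KS}. The phantom that we transport is Krah's.

Section 2 contains generalities on embeddings and gluing. In Section 3 we embed every category over $\Qb$ with a full exceptional collection in
the derived category of a Boolean lattice. In Section 4 we find Boolean lattices among vector bundles, on weighted projective lines and
on the three families of varieties. The theorems are deduced in Section 5.

\section{Embeddings and gluing}

In this section we fix the terminology and prove two lemmas.

By a \emph{category} over a field $F$ we mean an idempotent complete pretriangulated $F$-linear dg category in which all spaces
$\bigoplus_j\Hom(A,B[j])$ are finite dimensional. Functors are quasi-functors, and an \emph{embedding} is a fully faithful functor. The scalar extension
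of $\cA$ to a field $k\supseteq F$ is denoted by $\cA_k$; it preserves embeddings. We call a category \emph{exceptional} if it has a full exceptional
collection. Exceptional categories and their admissible subcategories are smooth and proper. The image of a smooth and proper category under
an embedding is admissible \cite{Or16}, and so it is the left term of a recollement \cite[Lemma 2.4]{Ch}.
In a semiorthogonal decomposition $\langle\cA,\cB\rangle$ we have $\RHom(\cB,\cA)=0$.

An embedding is \emph{complemented} if the right orthogonal of its image is exceptional (possibly zero). Composites and scalar extensions of complemented
embeddings are complemented. If the image is generated by some members of a full exceptional collection, then the embedding is complemented, as one sees by
mutating the other members to the left \cite{Bo}.

A functor $\Phi\colon\cB\to\cA$ defines a \emph{glued} category $\langle\cA,\cB\rangle$ in which $\RHom(A,B)=\RHom(A,\Phi B)$. A category with a
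semiorthogonal decomposition is determined by its two components and the bimodule $\RHom(A,B)$; see \cite[Section 4]{KL} or \cite[Section 3]{Or16}.
If $\cB=\perf F$ and $\Phi(F)=M$, we denote the glued category by $\cA[M]$. Up to equivalence it does not change when $M$ is shifted.
We will use the following special case of the uniqueness.
\begin{enumerate}
\item[(G)] Let $\cA\subseteq\cT$ be a full subcategory, and let $Y\in\cT$ be exceptional with $\RHom(Y,\cA)=0$. If the restriction of
$\RHom(-,Y)$ to $\cA$ is represented by $M$, then $\langle\cA,Y\rangle\simeq\cA[M]$.
\end{enumerate}
In particular, an embedding $\alpha\colon\cA\to\cT$ extends to an embedding $\cA[M]\to\cT[\alpha M]$, which is complemented if $\alpha$ is.
Moreover, every exceptional category is obtained from zero by finitely many operations $\cA\mapsto\cA[M]$.

For a finite poset $P$, let $\D_F(P)$ be the bounded derived category of functors from $P$ to finite dimensional $F$-vector spaces. The indecomposable
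projective $\Pi_p$ has the value $F$ at the points $q\geq p$ and zero elsewhere, so $\RHom(\Pi_p,M)=M(p)$. The indecomposable projectives form a
full exceptional collection, and so do the indecomposable injectives. If $i\colon P\to P'$ is the inclusion of a full subposet, then the derived left Kan extension
$i_!$ is left adjoint to restriction and sends $\Pi_p$ to $\Pi_p$. Hence it is a complemented embedding.

Let $B_N$ be the poset of subsets of $\{1,\dots,N\}$. An \emph{$N$-cube} in a category $\cT$ over $F$ is a family of objects $X_I$, $I\in B_N$, such that
$$\RHom(X_I,X_J)\simeq\begin{cases}F&\text{if } I\subseteq J,\\ 0&\text{otherwise,}\end{cases}$$
and such that composites of nonzero maps $X_I\to X_J\to X_{J'}$ are nonzero.

\begin{lem}\label{lem:cube}
The subcategory generated by an $N$-cube is equivalent to $\D_F(B_N)$.
\end{lem}

\begin{proof}
Choose nonzero maps $f_I\colon X_\emptyset\to X_I$. For $I\subseteq J$ there is a unique $f_{JI}\colon X_I\to X_J$ with $f_{JI}f_I=f_J$,
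and uniqueness gives $f_{J'J}f_{JI}=f_{J'I}$. Thus the derived endomorphism algebra of $\bigoplus_I X_I$ has cohomology only in degree zero, where it is
the incidence algebra of the self-dual poset $B_N$. Now apply derived Morita theory \cite{Ke}.
\end{proof}

The next lemma is a form of the rigidity of semiorthogonal decompositions; compare \cite{BOR}.

\begin{lem}\label{lem:descent}
Let $\cT$ be an exceptional category over $\Qb$ and let $k\supseteq\Qb$ be a field. Then every admissible subcategory $\cA\subseteq\cT_k$ is the scalar
extension of an admissible subcategory of $\cT$.
\end{lem}

\begin{proof}
Write $\cT=\perf B$ for a proper dg algebra $B$, and $\cT_k=\langle\cA,\cA'\rangle$. Take the triangle $G'\to B\otimes k\to G$ with $G\in\cA$ and $G'\in\cA'$.
Then $G$ and $G'$ generate $\cA$ and $\cA'$ as thick subcategories. The triangle comes from a triangle $\mathcal{G}'\to B\otimes R\to\mathcal{G}$ of perfect
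$B\otimes R$-modules, where $R\subseteq k$ is a finitely generated $\Qb$-algebra. Derived Hom complexes between such modules are perfect over $R$ and commute with base change.
After inverting an element of $R$ we may therefore assume that $\RHom(\mathcal{G}',\mathcal{G})=0$.

Let $G'_0\to B\to G_0$ be the fibre at a closed point $s$ of ${\rm Spec}\,R$. Since $\RHom(G_0',G_0)=0$, the thick subcategories generated by $G_0$ and $G_0'$ form
a decomposition $\cT=\langle\cA_0,\cA_0'\rangle$. The perfect complexes $\RHom(G_0'\otimes R,\mathcal{G})$ and $\RHom(\mathcal{G}',G_0\otimes R)$ vanish at $s$,
hence at the generic point. This gives $G\in(\cA_0)_k$ and $G_0\otimes k\in\cA$. So $\cA=(\cA_0)_k$, and $\cA_0$ is admissible because it is smooth and proper.
\end{proof}

\section{Posets and simplicial complexes}

In this section we show that the categories $\D(B_N)$ contain all exceptional categories, first over $\Q$ and then over $\Qb$.

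Let $P$ be a finite poset. A \emph{$P$-complex} is a finite simplicial complex $Z$, together with a vertex $o$ and subcomplexes $Z_p\ni o$ for $p\in P$, such that
$Z_p\subseteq Z_q$ whenever $p\leq q$. The relative simplicial chain complexes define an object
$$C(Z)\colon p\longmapsto C_*(Z_p,o;\Q)$$
of $\D_\Q(P)$, with $n$-chains placed in cohomological degree $-n$.

\begin{lem}\label{lem:realize}
Every object of $\D_\Q(P)$ is isomorphic to a shift of $C(Z)$ for some $P$-complex $Z$.
\end{lem}

\begin{proof}
A bounded complex of projectives is obtained from zero by repeatedly taking the cone of a map whose source is a shift of some $\Pi_p$. The zero object
comes from $Z=\{o\}$. So it suffices to treat the cone of a map $c\colon\Pi_p[n]\to C(Z)$. Such a map is a class $c\in\widetilde{H}_n(Z_p;\Q)$.

Joining $Z$ and all the $Z_q$ with two new vertices replaces $C(Z)$ by $C(Z)[1]$. By Serre's theorem \cite{Se}, the stable Hurewicz map is a rational isomorphism.
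After suspending sufficiently often, we may thus assume that $n\geq 1$ and that $ec=f_*[S^n]$ for an integer $e\neq0$ and a map $f\colon S^n\to Z_p$. We may take $f$ to be simplicial
for some triangulation of $S^n$.

Form $Z'$ by attaching to $Z$ the simplicial mapping cylinder of $f$, and then a cone on $S^n$. Let $Z'_q$ be the union of $Z_q$ and the new simplices
if $q\geq p$, and let $Z'_q=Z_q$ otherwise. Then
$$C(Z')/C(Z)=\Pi_p\otimes C_*(Z'_p,Z_p;\Q)\simeq\Pi_p[n+1],$$
and the connecting map $\Pi_p[n]\to C(Z)$ is $\pm ec$. Hence $C(Z')$ is isomorphic to the cone of $c$.
\end{proof}

\begin{lem}\label{lem:extend}
For every $M\in\D_\Q(P)$ there are a finite poset $P'$ and a complemented embedding $\D_\Q(P)[M]\to\D_\Q(P')$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:realize} we may assume that $M=C(Z)$. Let $X$ be the poset of nonempty simplices of $Z$, ordered by inclusion, with one further maximal
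element $\infty$ which lies above exactly those simplices that do not contain $o$. On the disjoint union $P'=X\sqcup P$ we keep the two given orders, and we add the relations
$$\sigma<p\quad\text{ for } p\in P \text{ and every simplex }\sigma\text{ of }Z_p.$$
This is a partial order, since the $Z_p$ are subcomplexes which increase with $p$.

Let $i\colon P\to P'$ and $j\colon X\to P'$ be the inclusions. No element of $P$ lies below an element of $X$. So objects in the image of $i_!$ vanish on $X$, and
we obtain
$$\D_\Q(P')=\langle i_!\D_\Q(P),\,j_!\D_\Q(X)\rangle.$$
Let $E$ be the indecomposable injective over $X$ at $\infty$. Its value is $\Q$ at the points $x\leq\infty$ and zero elsewhere. The object $Y=j_!E$ is exceptional, and
the restriction of $\RHom(-,Y)$ to $\D_\Q(P)$ is represented by $Y|_P$.

We compute $Y|_P$. The value $Y(p)$ is the homotopy colimit of $E$ over the simplices of $Z_p$. So it is the normalized bar complex, whose term in homological degree $m$ is
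$$\bigoplus_{\sigma_0\subsetneq\dots\subsetneq\sigma_m\text{ in }Z_p}E(\sigma_0).$$
A summand vanishes precisely when $o\in\sigma_0$, that is, when all the $\sigma_l$ contain $o$. Therefore $Y(p)=C_*({\rm sd}\,Z_p,O_p;\Q)$, where ${\rm sd}\,Z_p$ is the barycentric subdivision
and $O_p$ is the closed star of $o$ in it. Since $O_p$ is a cone, the subdivision map $C_*(Z_p,o;\Q)\to Y(p)$ is a quasi-isomorphism. It is natural in $p$, so $Y|_P\simeq M$.

By (G), the subcategory $\langle i_!\D_\Q(P),Y\rangle$ is equivalent to $\D_\Q(P)[M]$. It is generated by members of the full exceptional collection formed by the
projectives of $P$ and the images under $j_!$ of the injectives of $X$. So the embedding is complemented.
\end{proof}

\begin{prop}\label{prop:Q}
Every exceptional category over $\Q$ has a complemented embedding in $\D_\Q(B_N)$ for all large $N$.
\end{prop}

\begin{proof}
Suppose that $\alpha\colon\cA\to\D_\Q(P)$ is a complemented embedding and $M\in\cA$. Lemma \ref{lem:extend} gives complemented embeddings
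$\cA[M]\to\D_\Q(P)[\alpha M]\to\D_\Q(P')$. By induction, every exceptional category has a complemented embedding in some $\D_\Q(P)$. Finally, the map
$p\mapsto\{q\mid q\leq p\}$ identifies $P$ with a full subposet of $B_N$ for any $N\geq|P|$.
\end{proof}

To pass to $\Qb$, we store an algebraic number in an exceptional module over an algebra defined over $\Q$.

\begin{lem}\label{lem:number}
Let $M\in\D_{\Qb}(P)$. There are an exceptional category $\cB$ over $\Q$, a functor $\Phi\colon\cB\to\D_\Q(P)$ and an exceptional object $Y\in\cB_{\Qb}$ with $\Phi_{\Qb}(Y)\simeq M$.
\end{lem}

\begin{proof}
After a shift, $M$ is a complex $\Qb\otimes Q_0\to\dots\to\Qb\otimes Q_s$, where the $Q_l$ are projective representations of $P$ over $\Q$. Its differentials lie in
$K\otimes\Hom(Q_l,Q_{l+1})$ for some number field $K=\Q(a)$, say of degree $d$. Let $F(z,t)$ be the homogenized minimal polynomial of $a$, and put $C=\Q[z,t]/(F)$.
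Evaluation at $(z,t)=(1,a)$ is injective on every homogeneous component $C_e$, and it maps $C_d$ onto $K$. So the differentials lift uniquely to elements
$\delta_l\in C_d\otimes\Hom(Q_l,Q_{l+1})$, and these satisfy $\delta_{l+1}\delta_l=0$.

Let $\cB$ be the bounded derived category of finite dimensional graded $C$-modules concentrated in degrees $0,\dots,sd$. The truncations of the free modules $C(-e)$, $0\leq e\leq sd$,
are the indecomposable projectives, and they form a full exceptional collection. Define
$$\Phi(T)={\rm Tot}\big(T_0\otimes Q_0\xrightarrow{\delta_0}T_d\otimes Q_1\xrightarrow{\delta_1}\cdots\longrightarrow T_{sd}\otimes Q_s\big).$$
Let $Y$ be the truncation of the $C_{\Qb}$-module $\Qb[z]=C_{\Qb}/(t-az)$. Then $\Phi_{\Qb}(Y)=M$.

Write $F=(t-az)G$ over $\Qb$, so that $G(1,a)\neq0$. The module $\Qb[z]$ has the periodic free resolution
$$\cdots\longrightarrow C_{\Qb}(-d-1)\xrightarrow{t-az}C_{\Qb}(-d)\xrightarrow{\;G\;}C_{\Qb}(-1)\xrightarrow{t-az}C_{\Qb}.$$
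Its terms in homological degrees $2l$ and $2l+1$ are generated in degrees $ld$ and $ld+1$. Truncation is exact and kills the terms beyond homological degree $2s$. Hence
$\RHom(Y,Y)$ is the complex
$$\Qb\xrightarrow{\,0\,}\Qb\xrightarrow{G(1,a)}\Qb\xrightarrow{\,0\,}\cdots\xrightarrow{\,0\,}\Qb\xrightarrow{G(1,a)}\Qb$$
in degrees $0,\dots,2s$. Its cohomology is $\Qb$, in degree zero.
\end{proof}

\begin{prop}\label{prop:Qbar}
Every exceptional category over $\Qb$ embeds in $\D_{\Qb}(B_N)$ for all large $N$.
\end{prop}

\begin{proof}
By the induction in Proposition \ref{prop:Q}, it is enough to embed $\D_{\Qb}(P)[M]$ for $M\in\D_{\Qb}(P)$. Take $\cB$, $\Phi$ and $Y$ as in Lemma \ref{lem:number}, and let
$\cT=\langle\D_\Q(P),\cB\rangle$ be glued along $\Phi$. This is an exceptional category over $\Q$, so it embeds in $\D_\Q(B_N)$ for large $N$.
By (G), the subcategory $\langle\D_{\Qb}(P),Y\rangle$ of $\cT_{\Qb}$ is equivalent to $\D_{\Qb}(P)[M]$.
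\end{proof}

\section{Cubes of vector bundles}

In this section we construct $N$-cubes in the four families of categories. The base field $k$ is any field of characteristic zero.

We begin with a weighted projective line $\X=\X(\mathbf{p},\boldsymbol\lambda)$. Weights equal to $1$ can be discarded, and we assume that $n\geq3$ and that all $p_i\geq2$.
The homogeneous coordinate algebra $\bS$ is the quotient of $k[x_1,\dots,x_n]$ by a regular sequence of $n-2$ linear combinations of the powers $x_i^{p_i}$. It is graded by the
group $\mathbf{L}$ with generators $\vec{x}_i$ and relations $p_i\vec{x}_i=\vec{c}$. Every element of $\mathbf{L}$ has a unique normal form $\sum l_i\vec{x}_i+l\vec{c}$
with $0\leq l_i<p_i$. We put $\vec{x}_I=\sum_{i\in I}\vec{x}_i$. The algebra $\bS$ is Gorenstein of dimension two, and $\Ext^2_\bS(k,\bS)$ lies in degree
$\vec\omega=(n-2)\vec{c}-\sum_i\vec{x}_i$.

We identify $\svect\X$ with the singularity category $\D^{\mathbf{L}}_{\rm sg}(\bS)$; see \cite[Proposition 3.6]{Ch}. By the tilting theorem of \cite{HIMO}, the latter is equivalent,
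through the canonical functor, to the bounded derived category of graded modules supported on the interval $[0,\vec{c}+2\vec\omega]$ of $\mathbf{L}$. So the simple modules
$k(-\vec{l})$, for $\vec{l}$ in this interval, form a full exceptional collection. The category is defined over $\Qb$ if the parameters are.

For $p'_n<p_n$, let $i'\colon\svect\X'\to\svect\X$ be Chen's embedding, where $\X'$ has the weights $(p_1,\dots,p_{n-1},p'_n)$; see \cite[Proposition 4.4]{Ch}.

\begin{prop}\label{prop:wpl}
Assume that $p_1,\dots,p_N\geq3$. Then the following statements hold:
\begin{enumerate}
\item there is a complemented embedding $\D_k(B_N)\to\svect\X$;
\item if $N<n$ and $p'_n<p_n$, then $\D_k(B_N)$ embeds in $\svect\X/{\rm Im}\;i'$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $X_I=k(-\vec{x}_I)[\,|I|\,]$ for $I\in B_N$. We first work in the derived category of graded modules. The minimal free resolution of $k$ is Tate's complex \cite{Ta}. It
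is an exterior algebra on generators of degrees $\vec{x}_i$, tensored with a divided power algebra on $n-2$ generators of degree $\vec{c}$ and homological degree two.
So its generators have the degrees $\vec{x}_H+m\vec{c}$ with $H\subseteq\{1,\dots,n\}$ and $m\geq0$.

If $i\in I\setminus J$, then $\vec{x}_i$ has the coefficient $p_i-1\geq2$ in the normal form of $\vec{x}_J-\vec{x}_I$, so no generator has this degree. If $I\subseteq J$, then exactly one
generator has it, in homological degree $|J\setminus I|$. Restriction of scalars gives an algebra map from $\Ext^*_\bS(k,k)$ to the exterior algebra $\Ext^*_{k[x_1,\dots,x_n]}(k,k)$, which is bijective in
degree one. So products of degree one classes with distinct indices are nonzero. Thus the $X_I$ form a cube.

Next we claim that $\RHom(X_I,F)=0$ for each term $F$ of the minimal resolution of $k(-\vec{x}_J)$. Otherwise we would have $\vec{x}_I-\vec{x}_J-\vec{x}_H-m\vec{c}=\vec\omega$ for some $H$ and $m\geq0$, that is,
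$$\vec{x}_I-\vec{x}_J+\vec{x}_{\{1,\dots,n\}\setminus H}=(n-2+m)\vec{c}.$$
On the left, each $\vec{x}_i$ has a coefficient of absolute value less than $p_i$. So all these coefficients vanish, which contradicts $n\geq 3$. By the claim we may replace $k(-\vec{x}_J)$ by the shift of
an arbitrarily high syzygy without changing the maps from $X_I$. For two modules, $\Ext^j$ agrees with the Hom space in the singularity category when $j>2$; see \cite{Buc}. Hence the $X_I$ remain a cube in $\svect\X$.

Since $\vec{c}+2\vec\omega=(n-3)\vec{c}+\sum_i(p_i-2)\vec{x}_i$, they belong, up to shift, to the full exceptional collection above. This proves (1).

The quotient in (2) is equivalent to the kernel of the right adjoint $i'_\rho$ of $i'$. By \cite[Lemma 4.3(4)]{Ch}, this functor kills $k(\vec{l})$ when $l_n\geq p'_n$.
So the cube formed by the objects $X_I(-\vec{x}_n)$ lies in the kernel.
\end{proof}

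\begin{prop}\label{prop:flag}
There are complemented embeddings of $\D_k(B_N)$ in $\D^b(\mathbb{F}_1^N)$, and in $\D^b(\Fl_n)$ for every $n\geq3N$.
\end{prop}

\begin{proof}
Let $E\subset\mathbb{F}_1$ be the exceptional curve and $H$ the pullback of a line. The collection $\cO,\cO(E),\cO(H),\cO(2H)$ is full and exceptional, and $\RHom(\cO,\cO(E))=k$.
By the K\"unneth formula, the exterior products of copies of $\cO$ and $\cO(E)$ form a cube, and it lies in the product collection.

On $\Fl_n$ let $\mathcal{V}_j$ be the tautological subbundles and $\mathcal{L}_j=\mathcal{V}_j/\mathcal{V}_{j-1}$. Forgetting $\mathcal{V}_j$ is a $\mathbb{P}^1$-fibration. On its fibres,
$\mathcal{L}_j$ and $\mathcal{L}_{j+1}$ have degrees $-1$ and $1$, and the other $\mathcal{L}_l$ are trivial. Its relative canonical bundle is $\mathcal{L}_j\otimes\mathcal{L}_{j+1}^{-1}$. Put
$$\omega_I=\bigotimes_{i\in I}\big(\mathcal{L}_{3i-2}\otimes\mathcal{L}_{3i-1}^{-1}\big),\qquad X_I=\omega_I[\,|I|\,].$$
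If $i\in I\setminus J$, then $\omega_I^{-1}\otimes\omega_J$ has degree $-1$ on the fibres of the map which forgets $\mathcal{V}_{3i-1}$. So it has no cohomology.

If $I\subseteq J$, then $\omega_I^{-1}\otimes\omega_J=\omega_{J\setminus I}$ is the relative canonical bundle of the map which forgets all $\mathcal{V}_{3i-2}$ with $i\in J\setminus I$. The fibres are
products of $|J\setminus I|$ projective lines, and the base is a partial flag variety. So the cohomology is $k$ in degree $|J\setminus I|$, and it restricts isomorphically to a fibre. By the K\"unneth formula on
that fibre, it is spanned by the product of the generators of the spaces $H^1(\omega_{\{i\}})$, $i\in J\setminus I$. Thus the $X_I$ form a cube.

The variety $\Fl_n$ is a tower of projective bundles. By \cite{Or92}, the bundles $\bigotimes_{j<n}\mathcal{L}_j^{c_j}$ form a full exceptional collection when each $c_j$ runs through any fixed
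set of $n-j+1$ consecutive integers. We can choose these sets so that all $\omega_I$ occur.
\end{proof}

For Picard rank one, the cube is made of complexes of Schur functors $\Sigma^\gamma\cU$ of the tautological bundle. We use the Borel--Weil--Bott theorem and Pieri's rule as in \cite{We}. We also need Olver's
nonvanishing result, for which see \cite[Section 1]{SW}.
\begin{enumerate}
\item[(O)] Let $\nu/\mu$ be a horizontal strip of $j$ boxes, with $\nu$ having at most $\dim K$ rows, and add these boxes to $\mu$ one at a time through partitions. Then the composite
$\Sigma^\mu K\otimes K^{\otimes j}\to\Sigma^\nu K$ of the corresponding Pieri projections is nonzero on $\Sigma^\mu K\otimes\Sym^jK$.
\end{enumerate}

\begin{prop}\label{prop:igr}
For all large $m$, the category $\D_k(B_N)$ embeds in $\D^b(\IGr(N+1,2m))$.
\end{prop}

\begin{proof}
Let $V$ be symplectic of dimension $2m$, let $W$ have dimension $r=N+1$, and put $G={\rm GL}(W)$. Consider
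$$A=\Sym(V\otimes W)/(\Lambda^2W),$$
the ring of functions on the isotropic maps $W\to V$. For large $m$ its defining equations form a regular sequence. All $A$-modules below are $G$-equivariant, and the centre of $G$ gives them a grading.
For a partition $\gamma$ put $F_\gamma=A\otimes\Sigma^\gamma W$.

\emph{Step 1: the modules.} On $\mathbb{P}=\mathbb{P}(W)$ consider the sequence $0\to\cK\to W\otimes\cO\to\cO(1)\to0$. For $I\in B_N$, let $\mu_I$ be the partition obtained from $(N,N-1,\dots,1)$ by adding one
box to each row $i\in I$. Put $d_I=N+2+|I|$. The sheaf
$$\cM_I=\Sym(V\otimes\cO(1))\otimes\Sigma^{\mu_I}\cK\otimes\cO(d_I)$$
is a module over $A$, because $\Lambda^2\cO(1)=0$. It has no higher cohomology, and
\begin{equation}\label{eq:M}
M_I=H^0(\mathbb{P},\cM_I)=\bigoplus_{d\geq d_I}\Sym^{d-d_I}V\otimes\Sigma^{(d,\mu_I)}W.
\end{equation}

\emph{Step 2: the Ext groups.} We have $M_I\otimes^{\rm L}_Ak={\rm R}\Gamma(\mathbb{P},\cM_I\otimes^{\rm L}_Ak)$. At a point of $\mathbb{P}$ with subspace $K\subset W$, the fibre of $\Sym(V\otimes\cO(1))$ is the quotient
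of $\Sym(V\otimes W)$ by the ideal generated by $V\otimes K$. The equations $\Lambda^2W$ lie in the product of this ideal with the maximal ideal. So Tate's resolution \cite{Ta} of the fibre over $A$ is minimal.
Therefore the homogeneous bundle $\Tor^A_*(\cM_I,k)$ has the same composition factors as
$$\Lambda(V\otimes\cK)\otimes\Sym\big(\Lambda^2\cK\oplus\cK(1)\big)\otimes\Sigma^{\mu_I}\cK\otimes\cO(d_I),$$
where the exterior and symmetric generators have homological degrees one and two. These factors have the form $\Sigma^\nu\cK\otimes\cO(d_I+j)$ with $j\geq0$ and $|\nu|\geq|\mu_I|+j$. Equality occurs only for the summands of
$\Sym^j(\cK(1))\otimes\Sigma^{\mu_I}\cK\otimes\cO(d_I)$.

We determine when the cohomology of such a factor is one of the representations $\Sigma^{(d,\mu_J)}W$, $d\geq d_J$, which occur in $M_J$. By Bott's theorem, a representation in higher cohomology has a second row
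longer than $d_I$, whereas the rows of $\mu_J$ have length at most $N+1<d_I$. So only $H^0$ matters, and we need $\nu=\mu_J$ and $d_I+j=d\geq d_J$. This gives $j\geq|J|-|I|$, while $|\nu|\geq|\mu_I|+j$ gives $j\leq|J|-|I|$.
Hence $j=|J|-|I|$ and $d=d_J$. By Pieri's rule, there is exactly one such factor if $I\subseteq J$, and none otherwise. It lies in homological degree $2j$.

The representation $\Sigma^{(d_J,\mu_J)}W$ occurs once in \eqref{eq:M} for $M_J$. Thus, if $F_\bullet$ is the minimal free resolution of $M_I$, the whole complex $\Hom(F_\bullet,M_J)$ is $k[-2|J\setminus I|]$ for $I\subseteq J$,
and zero otherwise.

\emph{Step 3: the products.} The cohomology operators of the complete intersection $A$ form a natural map $\chi\colon\cM\to\cM\otimes\Lambda^2W[2]$; see \cite{Ei}. For $i\notin I$, compose $\chi$ with
$\Lambda^2W\otimes\cO\to\cK(1)$ and with the Pieri projection. This gives a map $\cM_I\to\cM_{I\cup\{i\}}[2]$. Let $\theta\colon\cM_I\to\cM_J[2j]$ be a composite of $j$ such maps.

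On Tate's resolution, $\chi$ acts by contraction of the divided powers. So $\chi^j$ maps $\Tor_{2j}(\cM_I,k)$ onto $\Tor_0(\cM_I,k)\otimes\Sym^j(\Lambda^2W)$. Since $\mu_J/\mu_I$ is a horizontal strip, (O) shows that $\theta$ maps
$\Tor_{2j}(\cM_I,k)$ onto the irreducible bundle $\Tor_0(\cM_J,k)=\Sigma^{\mu_J}\cK\otimes\cO(d_J)$. By Step 2, no other composition factor of $\Tor_*(\cM_I,k)$ has $\Sigma^{(d_J,\mu_J)}W$ in its cohomology. Hence ${\rm R}\Gamma(\theta)$ induces a
nonzero map $\Tor_{2j}(M_I,k)\to\Tor_0(M_J,k)$. It follows that the $M_I[2|I|]$ satisfy the conditions for a cube.

\emph{Step 4: passage to the Grassmannian.} Let $\ell$ be the maximum of the numbers $d_J+|\mu_J|$; it does not depend on $m$. Put $T=\bigoplus_{|\gamma|\leq\ell}F_\gamma$ and $\Gamma={\rm End}(T)$. The exact functor $\Hom(T,-)$ sends $F_\gamma$ to
a projective $\Gamma$-module if $|\gamma|\leq\ell$, and to zero otherwise. The only generator that contributes in Step 2 has degree at most $\ell$. So this functor preserves the Ext groups between the $M_I$, and we obtain an $N$-cube in $\perf\Gamma$.

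Restriction to the injective maps $W\to V$ takes $F_\gamma$ to the bundle $\Sigma^\gamma\cU$ on $\IGr(r,V)$. By Kapranov's theorem \cite{Ka}, on the ordinary Grassmannian we have
$$\RHom(\Sigma^{\beta}\cU,\Sigma^{\beta'}\cU)=\Hom_G\big(\Sigma^{\beta}W,\Sym(V\otimes W)\otimes\Sigma^{\beta'}W\big)$$
whenever $\beta_1,\beta'_1\leq2m-r$. Now compare the Koszul resolution $\Lambda^\bullet(\Lambda^2\cU)$ of the structure sheaf of $\IGr(r,V)$ with the Koszul resolution of $A$. For large $m$ it follows that
$\RHom(\Sigma^\gamma\cU,\Sigma^{\gamma'}\cU)=\Hom(F_\gamma,F_{\gamma'})$ on $\IGr(r,V)$ whenever $|\gamma|,|\gamma'|\leq\ell$. So $\perf\Gamma$ embeds in $\D^b(\IGr(r,V))$, and Lemma \ref{lem:cube} applies.
\end{proof}

\section{The main result}

In this section we combine the embeddings of Sections 3 and 4. For $N\geq3$ we consider the following list of categories over $k$:
\begin{enumerate}
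\item[(a)] $\svect\X$, where $\X$ has at least $N$ weights $\geq3$ and arbitrary parameters;
\item[(b)] $\D^b(\Fl_n)$ with $n\geq3N$;
\item[(c)] $\D^b(\mathbb{F}_1^{N})$;
\item[(d)] $\D^b(\IGr(N+1,2m))$ with $m$ large compared with $N$;
\item[(e)] the quotient $\svect\X/{\rm Im}\;i'$ in Chen's recollement, where $p_1,\dots,p_N\geq3$, $N<n$ and $p'_n<p_n$.
\end{enumerate}

\begin{thm}\label{thm:main}
Let $k$ be a field containing $\Qb$. Then the following statements hold:
\begin{enumerate}
\item if $\cA_0$ is an admissible subcategory of an exceptional category over $\Qb$, then for all large $N$ each category $\cT$ in {\rm (a)--(e)} has a recollement with left term $(\cA_0)_k$;
\item conversely, every admissible subcategory of $\svect\X$ with parameters in $\mathbb{P}^1(\Qb)$, of $\D^b(\Fl_n)$, of $\D^b(\mathbb{F}_1^N)$ or of $\D^b(\IGr(r,2m))$ has this form $(\cA_0)_k$.
\end{enumerate}
\end{thm}

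\begin{proof}
(1) By Proposition \ref{prop:Qbar}, the category $(\cA_0)_k$ embeds in $\D_k(B_N)$ for large $N$. The latter embeds in $\cT$ by Propositions \ref{prop:wpl}, \ref{prop:flag} and \ref{prop:igr}.
The image is admissible because $(\cA_0)_k$ is smooth and proper.

(2) The first three categories are scalar extensions of exceptional categories over $\Qb$; here $\svect\X=0$ if fewer than three weights exceed $1$. The fourth embeds by pullback in the derived category of the variety of isotropic flags of dimensions $1,\dots,r$. That variety is a tower
of projective bundles over $\Q$, so its derived category is exceptional. Now apply Lemma \ref{lem:descent}.
\end{proof}

\begin{thm}\label{thm:phantom}
For all large $N$ and every field $k$ of characteristic zero, each category in {\rm (a)--(e)} contains a phantom. Each category in {\rm (a)--(c)} contains an exceptional collection which is not full and whose length is the rank
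of the Grothendieck group.
\end{thm}

\begin{proof}
Let $S$ be the blow-up of $\mathbb{P}^2$ in ten distinct points. Then $\D^b(S)$ has a full exceptional collection of length $13$. Krah \cite[Theorem 1.1]{Kr} exhibits $13$ divisor classes whose line bundles form an exceptional collection that is not full,
for points in general position over $\mathbb{C}$.

We may choose the points to be rational. Indeed, the line bundles are exceptional as a collection on a nonempty Zariski open set of configurations, and this set has rational points. Within it, fullness is an open condition, since it
amounts to the vanishing of the projection of a generator to the orthogonal. As fullness fails in general position, it fails throughout.

So we have a surface $S$ over $\Q$ and a decomposition $\D^b(S_k)=\langle\mathcal{P},L_1,\dots,L_{13}\rangle$ with $\mathcal{P}\neq0$. By additivity, the Grothendieck group and the Hochschild homology of $\mathcal{P}$ vanish. By
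Proposition \ref{prop:Q} and Section 4, the category $\D^b(S_k)$ embeds in each of (a)--(e) once $N$ is large, and the image of $\mathcal{P}$ is a phantom. In cases (a)--(c) the embedding is complemented. A full exceptional collection of the complement,
followed by the images of $L_1,\dots,L_{13}$, is then the required collection.
\end{proof}

\begin{rem}
Efimov \cite{Ef} proves that a smooth and proper category $\cA_0$ embeds in an exceptional one if and only if the class of its diagonal bimodule lies in the image of
$$K_0(\cA_0)\otimes K_0(\cA_0^{\rm op})\longrightarrow K_0(\cA_0\otimes\cA_0^{\rm op}).$$
This turns condition (1) of Theorem A into an intrinsic one. It holds, for example, for the derived category of every finite dimensional $\Qb$-algebra of finite global dimension. We have not used this result in the proofs.
\end{rem}

\begin{rem}
The category $\D_{\mathbb{C}}(B_N)$ is the $N$-th tensor power of the derived category of type $A_2$. It is the maximally graded singularity category of $y_1^3+\dots+y_N^3$, on which stability conditions of Gepner type were recently constructed
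in \cite{ALT}. For large $N$, the proof of Theorem \ref{thm:phantom} shows that it has nonzero admissible subcategories which carry no stability condition at all.
\end{rem}

\begin{rem}
We have not estimated the number $N$ in Theorem \ref{thm:phantom}, and the construction makes it very large. Our results do not decide whether phantoms occur for weighted projective lines with three weights, for projective spaces, or for ordinary Grassmannians.
\end{rem}

\end{document}
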